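\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\overline\Omega}
\newcommand{\p}{\partial}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bX}{\mathbf X}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Capillary water waves with zero contact angle]{Local well-posedness for capillary water waves with zero contact angle}
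\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an ideal liquid with surface tension that wets its container perfectly. The free surface is then tangent to the wall, and the liquid ends in a cusp along the moving contact line. Assuming that the contact is quadratic, we prove local well-posedness in $C^\infty$ in every dimension. The velocity may be large and rotational, no compatibility conditions are needed, and the solution is smooth up to the contact line.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The equations}
Let $n\geq2$ and let the container $\mc C\subset\R^n$ be an open set with smooth boundary $\Sigma$. A liquid occupies a region $\Om_t\subset\mc C$, bounded by a free surface $\Gamma_t$ and a part $B_t$ of the wall $\Sigma$. Its velocity $v$ and pressure $p$ obey the Euler equations
\begin{equation}\label{WW}
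\begin{cases}
v_t+v\cdot\nabla v+\nabla(p+V)=0,\quad \dv v=0&\text{in }\Om_t,\\
v\cdot\nu=0&\text{on }B_t,\\
p=\sigma H&\text{on }\Gamma_t,\\
\Gamma_t\text{ moves with normal velocity }v\cdot\nu.
\end{cases}
\end{equation}
Here $\nu$ is the outer unit normal, $H=\dv_{\Gamma_t}\nu$ is the mean curvature, $\sigma>0$ is the surface tension, and $V\in C^\infty(\R^n)$ is a given potential, such as that of gravity.

The system is closed by a condition on the contact line $\Gamma_t\cap\Sigma$. Young's law asks that the angle between $\Gamma_t$ and $B_t$ be a material constant $\vartheta$, and it makes the energy
\[
\int_{\Om_t}\Big(\frac12|v|^2+V\Big)\,dx+\sigma\big(|\Gamma_t|-\cos\vartheta\,|B_t|\big)
\]
a conserved quantity. This article concerns \emph{perfect wetting}, $\vartheta=0$. This case occurs whenever the spreading coefficient of the liquid on the solid is non-negative~\cite{dG}, and it is a standard setting for the sloshing of propellants in low gravity~\cite{RS}.

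\subsection{Contact lines}
When the free surface stays away from the wall, the local theory of \eqref{WW} is well understood; see for example \cite{BG,Sch,CS,SZ}. For a surface that touches the wall, Ming and Wang proved local well-posedness for planar irrotational flows, first for small positive angles~\cite{MW1} and then for all angles in $(0,\frac\pi2)$~\cite{MW2}. They use a contact law with friction and impose compatibility conditions on the data, and the regularity of their solutions is limited by corner singularities. Huang, Li and Wang~\cite{HLW} recently treated planar compressible flows with vorticity in the same range of angles. Without surface tension, de Poyferr\'e~\cite{dP} obtained a priori estimates for small positive angles in any dimension, and C\'ordoba, Enciso and Grubic~\cite{CEG} constructed planar flows whose free surface has cusps.

Positive angles have also been studied for Darcy flow~\cite{KM} and for viscous flow~\cite{GKLMS,GTY}. At angle zero, smooth solutions are known for the thin film equation, which is a parabolic model problem~\cite{GKO,John}. We are not aware of an earlier existence theorem for \eqref{WW} with $\vartheta=0$, even for planar irrotational flows near equilibrium.

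\subsection{Perfectly wetting domains}
We describe a point near $\Sigma$ by its nearest point $x'\in\Sigma$ and its signed distance $y$ to $\Sigma$, which is positive in $\mc C$.

\begin{df}\label{df:wet}
A bounded connected open set $\Om\subset\mc C$ is \emph{perfectly wetting} if:
\begin{enumerate}
\item $\p\Om=\Gamma\cup B$, where $\Gamma$ and $B\subset\Sigma$ are smooth compact embedded hypersurfaces with common boundary $\gamma=\Gamma\cap\Sigma\neq\emptyset$;
\item $\Om$ is a smooth domain near each point of $\p\Om\setminus\gamma$;
\item near $\gamma$ we have $\Om=\{x'\in B,\ 0<y<h(x')\}$, where $h$ is smooth up to $\gamma$ and comparable to $\dist(x',\gamma)^2$.
\end{enumerate}
\end{df}

Two examples are a drop of height $(1-|x'|^2)^2$ on a plane and a liquid in a cylindrical tank under a hemispherical meniscus. We call a diffeomorphism of $\R^n$ \emph{admissible} if it preserves $\mc C$. Such a map changes the distances to $\Sigma$ and to the contact line by locally bounded factors, so it preserves the class of perfectly wetting domains.

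The function $r=\sqrt h$ is a smooth defining function for $\gamma$ in $B$. We extend it across $\gamma$ and let $s\in\gamma$ be the point nearest to $x'$. Then $(s,r,y)$ are smooth coordinates near $\gamma$, in which
\begin{equation}\label{cusp}
\Om=\{r>0,\ 0<y<r^2\}.
\end{equation}
If $n=2$ the set $\gamma$ is finite, and derivatives in $s$ are to be ignored.

The cusp causes two difficulties. First, $\Om$ is not Lipschitz. Sobolev functions do not extend, the usual interpolation inequalities fail, and the Dirichlet--Neumann operator of a quadratic cusp has continuous spectrum~\cite{NT}. Second, the dispersion degenerates. Capillary waves of wave number $k$ on a layer of depth $r^2$ have squared frequency $\sigma|k|^3\tanh(r^2|k|)$. This is close to $\sigma r^2|k|^4$ when $r^2|k|\ll1$, and it vanishes on a contact line whose position is unknown.

\subsection{Smooth solutions and the main result}
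\begin{df}
A \emph{smooth perfectly wetting solution} on $[0,T]$ is a solution $(\Om_t,v,p)$ of \eqref{WW} with the following properties. The domain $\Om_0$ is perfectly wetting. We have $\Om_t=\Psi_t(\Om_0)$ for a smooth family of admissible diffeomorphisms with $\Psi_0=\mathrm{id}$. Finally, $v$ and $p$ are smooth on $\{(t,x):0\leq t\leq T,\ x\in\overline{\Om_t}\}$.
\end{df}

In particular, the contact angle of such a solution is zero at all times.

\begin{thm}\label{thm:main}
Let $n\geq2$ and let $\Om_0$ be perfectly wetting. Let $v_0\in C^\infty(\overline{\Om_0};\R^n)$ satisfy $\dv v_0=0$ in $\Om_0$ and $v_0\cdot\nu=0$ on $B_0$. Then for some $T>0$ the system \eqref{WW} has a unique smooth perfectly wetting solution on $[0,T]$ with data $(\Om_0,v_0)$. The solution depends continuously on the data.
\end{thm}

The last assertion is made precise in Theorem~\ref{thm:full}.

\begin{rem}
There is no smallness assumption and no Taylor sign condition. The wall may be curved, the surface need not be a graph, and the topology of $\Om_0$ is arbitrary. In contrast with \cite{MW1,MW2,HLW}, the data satisfy no compatibility conditions and no singularity forms at the contact line.
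\end{rem}

\begin{rem}
Our estimates lose a fixed number of derivatives, and we do not identify an optimal Sobolev class. We make no claim about contact of order higher than two.
\end{rem}

\subsection{Strategy of the proof}
The argument has three parts.

\step{The div--curl system.} We show that the classical $H^{k+1}$ estimate for vector fields tangent to the boundary holds on a perfectly wetting domain for every $k$, with no weights and no loss (Proposition~\ref{prop:divcurl}). Near the edge, the cross-sectional average of the field is controlled by conservation of mass and Hardy's inequality. The deviation from the average is small because the domain is thin.

\step{Lagrangian coordinates.} We fix the location of the degeneracy by writing the linearized equations along particle paths. This device has been used for gases near vacuum~\cite{JM,CS2} and for a degenerate KdV equation~\cite{GHM}. As in~\cite{CS2}, we estimate time derivatives first and recover spatial derivatives from elliptic equations. The div--curl estimate and a trace inequality exchange exactly one time derivative for one space derivative, which is what is needed for tame bounds.

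\step{Reduction to the surface.} We solve the nonlinear problem by the Nash--Moser theorem, as Lindblad~\cite{Lin} did for a smooth boundary. Since interpolation fails on $\Om$, we do not take the velocity as an unknown. Instead we prescribe the motion of the surface by a function $w$ and solve the Euler equations in the resulting domain. The condition $p=\sigma H$ then becomes an equation for $w$ on a smooth manifold with boundary. Near the edge $w$ is a displacement along the wall, like the hodograph variable for thin films in~\cite{John}.

\section{Estimates near a cuspidal edge}
Throughout this section $\Om$ is a fixed perfectly wetting domain. Positive definite matrices are understood to be symmetric, and constants may depend on a lower bound for their eigenvalues.

\subsection{Function spaces}\label{sect:spaces}
We write $\|\cdot\|_k$ for the norm of $H^k(\Om)$, $\|\cdot\|=\|\cdot\|_0$, and $|\cdot|_k$ for the $C^k$ norm in all variables on which a function depends. The space $H^1_0(\Gamma)$ consists of the $H^1$ functions that vanish on $\gamma$.

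Replacing $y$ by $y-r^2/2$ turns \eqref{cusp} into $\{r>\sqrt{2|y|}\}$, so $\p\Om$ is locally a continuous graph. Hence restrictions of smooth functions are dense in $H^k(\Om)$, the embedding $H^1\subset L^2$ is compact, and the Poincar\'e inequality holds \cite[Section~V.4]{EE}. The inner distance in $\Om$ is comparable to the Euclidean one. Therefore a function whose derivatives are all bounded extends smoothly to $\R^n$~\cite{Wh}. These functions form the space $C^\infty(\bO)$.

We set $(\curl\alpha)_{ij}=\p_i\alpha_j-\p_j\alpha_i$. A field $X\in L^2$ with $\dv X\in L^2$ is called \emph{tangent} if $\int X\cdot\nabla\phi=-\int\phi\dv X$ for all $\phi\in H^1(\Om)$. For smooth $X$ this means $X\cdot\nu=0$ on $\Gamma\cup B$, which near $\gamma$ reads
\begin{equation}\label{tangent}
X^y=0\ \text{ at }y=0,\qquad X^y=2rX^r\ \text{ at }y=r^2.
\end{equation}
These conditions force $rX^r=O(r^2)$, so $X$ is also tangent to $\gamma$. Its flow therefore preserves $\gamma$, $\Gamma$, $B$ and $\Om$.

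Using a partition of unity, we fix a field $Z\in C_c^\infty(\R^n;\R^n)$ that is tangent to $\Sigma$, equals $-\p_r$ near $\gamma$, and satisfies
\[
\rho:=Z\cdot\nu>0\quad\text{on }\Gamma\setminus\gamma.
\]
Near $\gamma$, the function $\rho$ is a smooth positive multiple of $r$. We also fix a linear extension operator $E$ from $\Gamma$ to $\R^n$, bounded in every $C^k$ and $H^k$~\cite{See}, such that $Ez$ is independent of $y$ near $\gamma$. If $z$ vanishes on $\gamma$, the field
\[
\Lambda z=E(z/\rho)\,Z
\]
has normal component $z$ on $\Gamma$ and $0$ on $B$.

For an integer $N\geq0$ and a smooth $f=O(r^N)$ with $f(\delta)=0$, Hardy's inequality states that
\begin{equation}\label{hardy1}
\int_0^\delta r^{-2N}f^2\,dr\lesssim\int_0^\delta r^{2-2N}(f')^2\,dr.
\end{equation}
We apply it along the parabolas $y=\tau r^2$, $0\leq\tau\leq1$, for which $dy\,dr=r^2d\tau\,dr$. For smooth $u=O(r^N)$ supported near $\gamma$, this gives
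\begin{equation}\label{hardy2}
\|r^{-N-1}u\|\lesssim\|r^{-N}Du\|.
\end{equation}

\begin{lem}\label{lem:basic}
We have
\begin{equation}\label{trace}
\|u\|_{H^k(\Gamma)}\lesssim\|u\|_{k+1},\qquad\|u\|_{L^\infty(\Om)}\lesssim\|u\|_n.
\end{equation}
If $k\geq1$ and $z\in H^k(\Gamma)\cap H^1_0(\Gamma)$, then
\begin{equation}\label{lift}
\|z/\rho\|_{H^{k-1}(\Gamma)}+\|\Lambda z\|_k\lesssim\|z\|_{H^k(\Gamma)}.
\end{equation}
\end{lem}
\begin{proof}
It suffices to consider smooth functions supported near $\gamma$. The trace inequality on the interval $(0,r^2)$ gives, uniformly in $\tau\in[0,1]$,
\begin{equation}\label{slice}
\int|u(s,r,\tau r^2)|^2\,dr\,ds\lesssim\|u/r\|^2+\|r\p_yu\|^2.
\end{equation}
The right side is $\lesssim\|u\|_1^2$ by \eqref{hardy2}. Applying this to derivatives of $u$, we bound the $H^k$ norm of $u$ on each surface $y=\tau r^2$ by $\|u\|_{k+1}$. The choice $\tau=1$ and the Sobolev embedding on these surfaces give \eqref{trace}.

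The bound for $z/\rho$ follows from $z/r=\int_0^1(\p_rz)(s,\tau r)\,d\tau$ and Minkowski's inequality. Since $E(z/\rho)$ is independent of $y$, the bound for $\Lambda z$ reduces to a bound for $r\p^\beta(z/r)$ in $L^2(\Gamma)$, $|\beta|\leq k$. This function differs from $\p^\beta z$ by a multiple of a derivative of $z/r$ of order $|\beta|-1$.
\end{proof}

\subsection{Tame bounds}\label{sect:tame}
The quantities in this article are determined by finitely many smooth \emph{inputs}. Each input is defined on the product of $\Gamma$, or of a closed ball, with compact intervals. Let $M_k$ be one plus the sum of their $C^k$ norms. Interpolation is valid on these sets, so $M_iM_j\lesssim M_lM_{i+j-l}$ for $l\leq\min(i,j)$.

We call a quantity $u$ \emph{tame} if for some $\ell$ we have $|u|_k\lesssim M_{k+\ell}$ for all $k$, with constants depending on $k$ and on a bound for $M_\ell$. Given finitely many tame coefficients, we set $A_k=M_{k+\ell_0}$, with $\ell_0$ so large that their $C^{k+1}$ norms are $\lesssim A_k$. We allow constants to depend on $A_{2n+1}$. Then
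\begin{equation}\label{product}
A_iA_j\lesssim A_{i+j},\qquad A_{i+n}A_j\lesssim A_k\quad\text{if }i\leq j\leq k\text{ and }i+j\leq k+1.
\end{equation}
Indeed, in the second inequality $A_{i+n}$ is bounded unless $i\geq1$ and $j\geq n+1$, and in that case $A_{i+n}A_j\lesssim A_{n+1}A_{i+j-1}$. We shall interpolate only the majorants $A_k$, and never norms of functions on $\Om$.

Sums, products and derivatives of tame quantities are tame. So are compositions, flows over bounded times, and inverse and implicit functions with Jacobian bounded below. To see this, suppose that derivatives of order $i\geq1$ of the maps involved are $\lesssim A_{i-1}$. A term in the chain rule of order $k$ is then bounded by $A_{j-1}A_{k_1-1}\cdots A_{k_j-1}\lesssim A_{k-1}$, where $k_1+\dots+k_j=k$. For inverses and flows we combine this with induction on $k$ and, for flows, Gronwall's inequality.

\subsection{The Dirichlet problem}
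Smoothness for the Dirichlet problem at an outward cusp is due to Steux~\cite{St} and Dauge~\cite{Da}. We also need a mixed problem, so we give a proof that covers both.

\begin{lem}\label{lem:dir}
Let $\ba$, $f$, $f_B$ be smooth up to the boundary, with $\ba$ positive definite. Suppose that near $\gamma$ the function $\psi\in H^1$ is a weak solution of
\[
\dv(\ba\nabla\psi)=f,\qquad\psi|_\Gamma=0,
\]
with either $\psi=0$ or $\nu\cdot\ba\nabla\psi=f_B$ on $B$. Then $\psi$ is smooth up to the boundary near $\gamma$. Its derivatives are uniformly bounded there when $\psi$ is bounded in $H^1$ and $\ba,f,f_B$ are bounded in $C^\infty$.
\end{lem}
\begin{proof}
The problem keeps its form in the coordinates $(s,r,y)$. In Taylor expansions at $\gamma$, give $r$ weight $1$ and $y$ weight $2$. The term $\ba^{yy}(s,0,0)\p_y^2$ lowers the weight by $4$, and the rest of the operator lowers it by at most $3$. In the conormal derivative, $\ba^{yy}(s,0,0)\p_y$ lowers the weight by $2$, and the rest by at most $1$.

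Suppose an approximate solution has interior error of weight $\geq j-4$ and, in the mixed case, conormal error of weight $\geq j-2$. For $j=2$ we can take zero. Add to it a polynomial of weight $j$,
\[
c_0r^j+c_1r^{j-2}y+y^2Q(r,y),
\]
with coefficients smooth in $s$. Choose $Q$ to remove the leading interior error. The conditions at $y=0$ and $y=r^2$ then determine $c_0$ and $c_1$. This replaces $j$ by $j+1$.

Each correction is divisible by $y-r^2$, and by $y(y-r^2)$ in the Dirichlet case. Borel's lemma, applied to the quotients, gives a smooth function that satisfies the Dirichlet conditions exactly and the other equations to infinite order at $\gamma$. Subtracting it, we may assume that $f$ and $f_B$ vanish to infinite order at $\gamma$.

If $u$ vanishes on $\Gamma$ and is supported near $\gamma$, then $\|u/r^2\|+\|u\|_{L^2(B)}\lesssim\|\p_yu\|$. Fix $N$ and let $W=\chi(r)(r+\epsilon)^{-N}$, where $\chi$ is a cutoff to $r<\delta$. Testing the equation with $W^2\psi$ gives
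\[
\|\nabla(W\psi)\|^2\lesssim\big(\|Wf\|+\|Wf_B\|_{L^2(B)}\big)\|\nabla(W\psi)\|+N^2\|W\psi/r\|^2+C_{N,\delta}\|\psi\|^2.
\]
Since $\|W\psi/r\|\lesssim\delta\|\nabla(W\psi)\|$, the middle term is absorbed for small $\delta$. Letting $\epsilon\to0$, we obtain $r^{-N}\psi\in L^2$ for every $N$.

Finally, consider a ball of radius $r^2/10$ around a point $(s,r,y)\in\bO$, rescaled to unit size. It meets at most one of $\Gamma$ and $B$, and the boundary and coefficients are uniformly smooth in it. Local elliptic estimates show that every derivative of $\psi$ is $O(r^N)$ for all $N$. Each step is uniform on bounded sets of data.
\end{proof}

\subsection{The div--curl system}
We begin with a cross-section. Let $K\subset\R^2$ be a bounded simply connected domain that is smooth except at the origin, near which it equals $\{r>0,\ 0<y<r^2\}$. In the next lemma, norms are taken over $K$.

\begin{lem}\label{lem:planar}
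Let $g$ be smooth and positive definite on $\overline K$, and let $LX=(\dv X,\curl(gX))$. If $X\in L^2(K)$ is tangent and $LX\in H^k$, then $X\in H^{k+1}$ and $\|X\|_{k+1}\lesssim\|LX\|_k$. The constant is locally uniform in $g$.
\end{lem}
\begin{proof}
\underline{Smooth data.} If $LX=0$, then $gX=\nabla\phi$ with $\phi\in H^1$. Hence $\int X\cdot gX=0$ and $X=0$.

Now let $F_1,F_2\in C^\infty(\overline K)$ with $\int F_1=0$. A variational Neumann problem for $\phi$ and a variational Dirichlet problem for $\psi$ give a tangent solution $X=g^{-1}\nabla\phi+\nabla^\perp\psi$ of $LX=(F_1,F_2)$. It is smooth away from the origin. Near the origin, define
\[
X_1^r(r)=\frac1{r^2}\int_0^r\!\!\int_0^{\tau^2}F_1(\tau,y)\,dy\,d\tau,\qquad
X_1^y(r,y)=\int_0^y\big(F_1-\p_rX_1^r\big)\,dy'.
\]
This field is smooth, satisfies \eqref{tangent}, and has divergence $F_1$. The extension of $X-X_1$ by zero is thus divergence free in a small disc. So it equals $\nabla^\perp\psi_1$, where $\psi_1\in H^1$ vanishes outside $K$. The function $\curl(g\nabla^\perp\psi_1)$ is smooth, and Lemma~\ref{lem:dir} shows that $\psi_1$ is smooth. Hence $X\in C^\infty(\overline K)$.

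\step{A weighted estimate of first order.} Set $\|u\|_{j,N}=\sum_{i\leq j}\|r^{i-N}D^iu\|$. Consider smooth tangent fields $X$ that vanish to order $k+2$ at the origin and are supported in the part $r<\delta$ of the cusp. We claim that, for small $\delta$,
\begin{equation}\label{weighted}
\|X\|_{j+1,k+1}\lesssim\|LX\|_{j,k},\qquad0\leq j\leq k.
\end{equation}

We start with $j=0$. By \eqref{tangent}, the flux $Q(r)=\int_0^{r^2}X^r\,dy$ satisfies $Q'=\int_0^{r^2}\dv X\,dy$. Inequality \eqref{hardy1} with $N=k+2$ gives $\|r^{-k-3}Q\|\lesssim\|r^{-k}\dv X\|$. On each vertical segment, the $L^2$ norms of $X^r-Q/r^2$ and $X^y$ are bounded by that of $r^2\p_yX$. Therefore
\begin{equation}\label{mass}
\|r^{-k-1}X\|\lesssim\|r^{-k}\dv X\|+\delta\|r^{-k}DX\|.
\end{equation}

Next, let $Y=r^{-k}X$, which is tangent, and let $S=g^{1/2}(DY)g^{-1/2}$. Every $2\times2$ matrix satisfies
\[
|S|^2=(\tr S)^2+(S_{12}-S_{21})^2-2\det S.
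\]
Here $\tr S=\dv Y$ and $\det S=\det DY$. The antisymmetric part of $S$ is that of $gDY$ divided by $\sqrt{\det g}$. With $f(r)=Y^r(r,r^2)$, Stokes' theorem and \eqref{tangent} give
\[
\int_K\det DY=\int_0^\delta2rff'\,dr=-\int_0^\delta f^2\,dr.
\]
By \eqref{slice} we conclude that $\|DY\|\lesssim\|LY\|+\|Y/r\|+\delta\|DY\|$. Together with \eqref{mass}, this proves \eqref{weighted} for $j=0$.

\step{Higher derivatives.} Assume \eqref{weighted} with $j-1$ in place of $j$. The field $\mc R=r\p_r+2y\p_y$ is tangent to both sides of the cusp. So the bracket $[\mc R,X]=\mc RX-(X^r,2X^y)$ belongs to the class under consideration. Moreover, $L[\mc R,X]-\mc RLX$ is a first order operator with smooth coefficients applied to $X$. The induction hypothesis for $X$ and $[\mc R,X]$ yields
\[
\|X\|_{j,k+1}+\|\mc RX\|_{j,k+1}\lesssim\|LX\|_{j,k}.
\]
Since $\p_r=r^{-1}\mc R-2yr^{-1}\p_y$ and $y/r\leq\delta$, it follows that
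\[
\|r^{j-k}\p_rD^jX\|\lesssim\|LX\|_{j,k}+\delta\|r^{j-k}D^{j+1}X\|.
\]
As $g_{rr}>0$, we can write $\p_yX$ as a combination of $\p_rX$, $X$ and $LX$ with smooth coefficients. Thus $\p_yD^jX$ obeys the same bound. Absorbing the last term proves \eqref{weighted}.

\step{Conclusion.} Let $\mc T$ be the space of smooth tangent fields on $\overline K$. Let $\mc T_0$ be the subspace of those that vanish to order $k+2$ at the origin; it has finite codimension. For the fields in \eqref{weighted}, inequality \eqref{hardy2} gives $\|LX\|_{k,k}\lesssim\|LX\|_k$. Using a cutoff, and the classical estimate away from the origin, we get
\[
\|X\|_{k+1}\lesssim\|LX\|_k+\|X\|_k,\qquad X\in\mc T_0.
\]
The embedding $H^{k+1}\subset H^k$ is compact, so $L$ has closed range on the closure $\overline{\mc T_0}$ in $H^{k+1}$. The closure $\overline{\mc T}$ is the sum of $\overline{\mc T_0}$ and a finite dimensional space, so $L$ has closed range on $\overline{\mc T}$ as well.

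By the first step, $L$ is then an isomorphism from $\overline{\mc T}$ onto $\{(F_1,F_2)\in H^k:\int F_1=0\}$. Uniqueness in $L^2$ shows that the field in the statement lies in $\overline{\mc T}$. Neither space depends on $g$, so the norm of $L^{-1}$ is locally bounded in $g$.
\end{proof}

\begin{prop}\label{prop:divcurl}
Let $g$ be smooth and positive definite on $\bO$, and let $k\geq0$. If $X\in L^2(\Om)$ is tangent and $\dv X,\curl(gX)\in H^k$, then $X\in H^{k+1}$ and
\begin{equation}\label{divcurl}
\|X\|_{k+1}\lesssim\|\dv X\|_k+\|\curl(gX)\|_k+\sum_{j=0}^k(1+|g|_{k+1-j})\|X\|_j.
\end{equation}
The constant depends on $g$ only through $|g|_1$ and a lower bound for $g$.
\end{prop}
\begin{proof}
We first allow the constant to depend on $g$ arbitrarily, and argue by induction on $k$. We may thus assume $X\in H^k$ and localize. Away from $\gamma$ the result is classical. Near $\gamma$ we use the coordinates $(s,r,y)$, transforming $X$ as a vector density and $\alpha=gX$ as a one-form. This preserves the hypotheses, and we may regard $X$ as a compactly supported field on $\R^{n-2}\times K$.

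We claim that $\p_sX\in H^k$, with the required bound. Let $\p_i$ be one of the derivatives in $s$. If $k\geq1$, we apply the induction hypothesis to the tangent field $\p_iX$. If $k=0$, let a superscript $\epsilon$ denote mollification in $s$. The gradient of the component $\alpha_i^\epsilon$ differs from $\p_i\alpha^\epsilon$ by components of $(\curl\alpha)^\epsilon$, so $\alpha_i^\epsilon\in H^1$. Since $\p_iX^\epsilon$ is tangent,
\[
\int\p_iX^\epsilon\cdot\p_i\alpha^\epsilon=\int(\dv X)^\epsilon\,\p_i\alpha_i^\epsilon+O\big(\|\p_iX^\epsilon\|\,\|\curl\alpha\|\big).
\]
Friedrichs' commutator lemma gives $\|\p_i\alpha^\epsilon-g\p_iX^\epsilon\|\lesssim\|X\|$. Hence $\|\p_iX^\epsilon\|\lesssim\|\dv X\|+\|\curl\alpha\|+\|X\|$, which proves the claim.

Let $\alpha'$ denote the $s$-components of $\alpha$, and let $\hat X=(X^r,X^y)$. The claim and the hypothesis on $\curl\alpha$ give $\alpha'\in H^{k+1}$. Eliminating the $s$-components of $X$, we can write $(\alpha_r,\alpha_y)=\hat g\hat X+\mathbf b\alpha'$. Here $\mathbf b$ is smooth and $\hat g$ is a Schur complement of $g$, so it is positive definite. It follows that the planar divergence of $\hat X$ and the planar curl of $\hat g\hat X$ lie in $H^k$.

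Testing with products of functions of $s$ and of $(r,y)$ shows that $\hat X(s,\cdot)$ is tangent on $K$ for almost every $s$. We apply Lemma~\ref{lem:planar} and integrate in $s$. Together with the claim, this gives $\hat X\in H^{k+1}$, and hence $X\in H^{k+1}$ with an estimate.

It remains to track the dependence on $g$. For a constant matrix $g_0$ we have proved
\[
\|X\|_{k+1}\lesssim\|\dv X\|_k+\|\curl(g_0X)\|_k+\|X\|_k.
\]
This inequality is stable under small changes of $g_0$, so it is uniform over compact sets of positive definite matrices. Apply it to $\chi X$, where $\chi$ runs through a partition of unity with supports of diameter $\epsilon$, and $g_0$ is a value of $g$ on the support of $\chi$. The only error of top order is $O(\epsilon|g|_1\|\chi X\|_{k+1})$, which is absorbed. The Leibniz rule bounds the other errors by the sum in \eqref{divcurl}.
\end{proof}

We now consider the Helmholtz problem
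\begin{equation}\label{helm}
gY=m+\nabla\phi,\qquad\dv Y=f,\qquad Y\text{ tangent},\qquad\int_\Om\phi=0.
\end{equation}
For $m,f\in L^2$ with $\int f=0$, the Lax--Milgram theorem gives a unique solution, and $\|Y\|+\|\phi\|_1\lesssim\|m\|+\|f\|$.

When a function $u$ depends on parameters, we let $[u]_k$ be the sum of the $L^2(\Om)$ norms of its derivatives of order at most $k$ in $x$ and the parameters, taken at a fixed value of the parameters.

\begin{cor}\label{cor:helm}
If $g,m,f$ are smooth in $x\in\bO$ and finitely many parameters, then so are $Y$ and $\phi$. If $|g|_{k+1}\lesssim A_k$ for all $k$, then
\begin{equation}\label{helmest}
[Y]_k+[DY]_k\lesssim\sum_{j\leq k}A_{k-j}\big([m]_j+[\curl m]_j+[f]_j\big).
\end{equation}
The same holds if the number of derivatives in one parameter is capped on both sides.
\end{cor}
\begin{proof}
Since $\curl(gY)=\curl m$, Proposition~\ref{prop:divcurl} and \eqref{trace} give smoothness in $x$. Difference quotients in the parameters solve problems of the same form, which gives joint smoothness.

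A parameter derivative $\p^\beta Y$ solves \eqref{helm} with data $\p^\beta m-[\p^\beta,g]Y$ and $\p^\beta f$. Apply the $L^2$ bound, and \eqref{divcurl} with index $k-|\beta|$. This bounds the left side of \eqref{helmest} by its right side plus $\sum_{j<k}A_{k-j}([Y]_j+[DY]_j)$. We conclude by induction and \eqref{product}.
\end{proof}

\subsection{Linear estimates}
The linearized equations will take the following form, for a vector field $\xi$ and functions $\theta$ and $z$:
\begin{gather}
g\xi_t+\omega\xi=\nabla\theta,\quad\dv\xi=0\ \text{ in }\Om,\qquad\xi\cdot\nu=0\ \text{ on }B,\qquad\xi\cdot\nu=z\ \text{ on }\Gamma,\label{lin1}\\
\theta_t+Pz=f\ \text{ on }\Gamma,\qquad Pz:=-\dv_\Gamma(\ba\nabla_\Gamma z)+\frac{\bc}{\rho}z.\label{lin2}
\end{gather}
The matrices $g,\omega$ are smooth on $[0,T]\times\bO$, the coefficients $\ba,\bc$ are smooth on $[0,T]\times\Gamma$, and $g,\ba$ are positive definite. If $\xi$ is smooth then $z=0$ on $\gamma$, because $\Gamma$ and $B$ are tangent there.

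Multiply the first equation of \eqref{lin1} by $\xi_t$, and use $\int_\Gamma z_t=0$, \eqref{trace} and the Poincar\'e inequality. We find that smooth solutions of \eqref{lin1} alone satisfy
\begin{equation}\label{interior}
\|\xi_t\|+\|\nabla\theta\|\lesssim\|\xi\|+\|z_t\|_{L^2(\Gamma)}.
\end{equation}
We call a smooth function \emph{flat} if it vanishes to infinite order at $t=0$.

\begin{prop}\label{prop:lin}
For each flat $f\in C^\infty([0,T]\times\Gamma)$, the system \eqref{lin1}--\eqref{lin2} has a unique smooth flat solution. If $f=0$ on $[0,\tau]$, then the solution vanishes on $[0,\tau]$. If $g,\omega,\ba,\bc,f$ are tame, then so is $z$.
\end{prop}
\begin{proof}
\underline{Time derivatives.} Let $\mc V$ be the space of fields $\xi\in L^2(\Om)$ for which there is $z\in H^1_0(\Gamma)$ with
\[
\int_\Om\xi\cdot\nabla\phi=\int_\Gamma z\phi\qquad\text{for all }\phi\in H^1(\Om).
\]
By \eqref{trace}, it is a Hilbert space with norm $(\|\xi\|^2+\|z\|_{H^1}^2)^{1/2}$. Taking $\phi=Ez$ gives $\|z\|_{L^2}^2\lesssim\|\xi\|\|z\|_{H^1}$. By \eqref{lift}, the symmetric form $\langle Pz,z'\rangle$ is bounded on $H^1_0(\Gamma)$, and $|\int\bc z^2/\rho|\lesssim\|z\|_{L^2}\|z\|_{H^1}$. Hence, for some $C$,
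\begin{equation}\label{coercive}
\|z\|_{H^1}^2\lesssim\langle Pz,z\rangle+C\|\xi\|^2.
\end{equation}
The weak form of the system is
\begin{equation}\label{weak}
\int_\Om(g\xi_t+\omega\xi)_t\cdot\xi'+\langle Pz,z'\rangle=\langle f,z'\rangle\qquad\text{for all }\xi'\in\mc V.
\end{equation}
Its Galerkin approximations with zero initial data are smooth and flat in $t$. Let $e_k=\|\p_t^{k+1}\xi\|+\|\p_t^kz\|_{H^1}$, and assume that $e_j\lesssim A_j$ for $j<k$.

Differentiate \eqref{weak} $k$ times, take $\xi'=\p_t^{k+1}\xi$, and integrate over $[0,t]$. The leading terms give one half of $\int g\p_t^{k+1}\xi\cdot\p_t^{k+1}\xi+\langle P\p_t^kz,\p_t^kz\rangle$. The only other term containing $\p_t^{k+1}z$ is $\langle\p_t^kf-[\p_t^k,P]z,\p_t^{k+1}z\rangle$, and we integrate it by parts in time. After this, every error is bounded by $e_k^2$, $A_ke_k$ or $A_{k-j}e_je_k$ with $j<k$, and those of the first kind occur only under the time integral. Using \eqref{coercive}, \eqref{product} and $\|\p_t^k\xi\|\leq\int_0^te_k$, we obtain
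\[
e_k(t)^2\lesssim A_k^2+\int_0^te_k^2.
\]
Thus $e_k\lesssim A_k$ for all $k$, and the approximations have a limit that solves \eqref{weak}. The same computation with $k=0$ and $f=0$ proves the uniqueness and vanishing statements.

The subspace $\{z'=0\}$ of $\mc V$ is the orthogonal complement in $L^2$ of the closed space $\nabla H^1$. So \eqref{weak} gives $g\xi_t+\omega\xi=\nabla\theta$. Every $z'\in H^1_0(\Gamma)$ of mean zero arises from an element of $\mc V$, namely the gradient of a solution of the Neumann problem. Therefore $\theta_t+Pz-f$ depends only on $t$. We add a function of $t$ to $\theta$ so that \eqref{lin2} holds and $\theta(0)=0$. Testing \eqref{lin2} with one fixed function controls the mean of $\theta$.

\step{Spatial derivatives.} We claim that for all $i,j\geq0$, uniformly in $t$,
\begin{equation}\label{ij}
\|\p_t^{i+1}\xi\|_j+\|\p_t^i\theta\|_{j+1}+\|\p_t^iz\|_{H^{j+1}(\Gamma)}\lesssim A_{i+j}.
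\end{equation}
We have proved this for $j=0$. We use induction on $j$ and, for fixed $j\geq1$, on $i$. The case $(i+1,j-1)$ and Lemma~\ref{lem:basic} give
\begin{equation}\label{trade}
\|\p_t^{i+1}\theta\|_{H^{j-1}(\Gamma)}+\|\Lambda\p_t^{i+1}z\|_j\lesssim A_{i+j}.
\end{equation}

By \eqref{lift}, the term $\bc z/\rho$ behaves like a term of first order. The classical theory of the Dirichlet problem on $\Gamma$ therefore gives, for $u\in H^j\cap H^1_0$,
\[
\|u\|_{H^{j+1}}\lesssim\|Pu\|_{H^{j-1}}+\sum_{l=1}^jA_{j+1-l}\|u\|_{H^l}.
\]
We apply this to the equation $P\p_t^iz=\p_t^if-\p_t^{i+1}\theta-[\p_t^i,P]z$. With \eqref{trade} and \eqref{product}, this bounds the last term of \eqref{ij}.

Next, the field $Y=\p_t^{i+1}(\xi-\Lambda z)$ is tangent, and
\[
\dv Y=-\dv\Lambda\p_t^{i+1}z,\qquad
\curl(gY)=-\curl\big(g\Lambda\p_t^{i+1}z+[\p_t^i,g]\xi_t+\p_t^i(\omega\xi)\big).
\]
If $i\geq1$, both right sides are $O(A_{i+j})$ in $H^{j-1}$, by \eqref{trade} and the induction hypothesis. Proposition~\ref{prop:divcurl} then bounds $\|\p_t^{i+1}\xi\|_j$.

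If $i=0$, we must first show that $\xi\in H^j$. By \eqref{helm} we have $\xi_t=S(t)\xi+\xi_*$, where $\xi_*$ is determined by $z_t$ and is bounded in $H^j$, and $S(t)\xi$ is the solution of \eqref{helm} with $m=-\omega\xi$ and $f=0$. By Proposition~\ref{prop:divcurl}, the operators $S(t)$ are bounded and continuous in $t$, both on $L^2$ and on $H^j$. Solving this linear ODE in $H^j$ and using uniqueness in $L^2$, we get $\xi\in H^j$. Now \eqref{divcurl} gives $\|\xi_t\|_j\lesssim\|\xi\|_j+A_j$, and Gronwall's inequality applies.

In both cases the bound for $\theta$ follows from \eqref{lin1}. This proves \eqref{ij}. By \eqref{trace}, the solution is smooth and $z$ is tame.
\end{proof}

\section{Local well-posedness for $w$}

\subsection{Reformulating the problem}
\subsubsection{The surface}
For $w\in C^\infty(\Gamma)$, let $\Phi_w(x)$ be the point reached from $x$ by following $Z$ for time $(Ew)(x)$. If $|w|_2$ is small, then $\Phi_w$ is an admissible diffeomorphism, and we set $\Om_w=\Phi_w(\Om)$. Lemma~\ref{lem:chart} shows that all nearby domains arise in this way.

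The function $\rho_w=(Z\cdot\nu)\circ\Phi_w$ on $\Gamma$ vanishes on $\gamma$ and is $C^1$-close to $\rho$. Hence $\rho_w/\rho$ is smooth and close to $1$. In particular, the derivative of the volume $|\Om_{w+c}|$ in the constant $c$ is positive and bounded below.

We can therefore fix $\epsilon_0>0$ with the following property. If $w\in C^\infty([0,T]\times\Gamma)$ satisfies
\begin{equation}\label{small}
\sup_t\|w(t)\|_{C^2(\Gamma)}<\epsilon_0,
\end{equation}
then there is a unique small smooth function $c(t)$ such that $|\Om_{w(t)+c(t)}|=|\Om_{w(0)}|$. We define
\[
\Phi(t)=\Phi_{w(t)+c(t)},\qquad\Om_t=\Phi(t)(\Om).
\]
The map $\Phi$ is tame in $w$. It does not change if we add to $w$ a small function of $t$ that vanishes at $t=0$.

\subsubsection{The flow in a prescribed domain}
Put $G=D\Phi^TD\Phi$, $J=\det D\Phi$ and $\mu=D\Phi^T\Phi_t$. We write the velocity as
\begin{equation}\label{v}
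v\circ\Phi=\Phi_t+D\Phi\,X.
\end{equation}
The two kinematic conditions in \eqref{WW} say that $X$ is tangent, and $\dv v=0$ says that $J_t+\dv(JX)=0$. The pullback of $v$ as a one-form is $GX+\mu$. With the Lie derivative $\mc L_Xm=X\cdot\nabla m+(DX)^Tm$, the momentum equation reads
\begin{equation}\label{momentum}
(\p_t+\mc L_X)(GX+\mu)=\nabla\big[(\tfrac12|v|^2-p-V)\circ\Phi\big].
\end{equation}
Following Weber's classical formulation, we solve
\begin{equation}\label{euler}
\begin{cases}
m_t+\mc L_Xm=0,\qquad m(0)=m_0,\\
GX+\mu=m+\nabla\phi,\qquad\dv(JX)=-J_t,\qquad X\text{ tangent},\qquad\int_\Om\phi=0,
\end{cases}
\end{equation}
and define the pressure by
\begin{equation}\label{p}
(\tfrac12|v|^2-p-V)\circ\Phi=\phi_t+X\cdot\nabla\phi.
\end{equation}
Then $(\Om_t,v,p)$ satisfies all of \eqref{WW} except the condition $p=\sigma H$. We take $m_0$ to be smooth on a fixed closed ball $\mc B$ whose interior contains $\bO$. Thus $w$ and $m_0$ can serve as the inputs of Section~\ref{sect:tame}.

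\begin{prop}\label{prop:euler}
There is an integer $\ell$ such that for each $R$ there exists $T_0>0$ with the following property. Let $T\leq T_0$, and let $(w,m_0)$ depend smoothly on a parameter $\lambda\in[-1,1]$. Assume \eqref{small} and $|w|_\ell+|m_0|_\ell<R$, where derivatives in $\lambda$ are included. Then \eqref{euler} has a unique solution that is smooth on $[-1,1]\times[0,T]\times\bO$, and $m,X,\phi$ are tame.
\end{prop}
\begin{proof}
We iterate, starting from $m^0=m_0$. Given $m^l$, the second line of \eqref{euler} defines $X^l$. Indeed, it is \eqref{helm} for $Y=JX$ and $g=G/J$, and $\int J_t=0$ by the choice of $c$. The flow of $X^l$ preserves $\bO$, so the first line defines $m^{l+1}$. All iterates are smooth.

Write $\bfm=(m,\curl m)$ and $\bX=(X,DX)$. For the moment, let $[\cdot]_k$ involve only derivatives in $(\lambda,x)$. Corollary~\ref{cor:helm} gives
\begin{equation}\label{Xm}
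[\bX^l]_k\lesssim\sum_{j\leq k}A_{k-j}\big(1+[\bfm^l]_j\big).
\end{equation}
The Lie derivative commutes with the exterior derivative, so $(\p_t+X^l\cdot\nabla)\bfm^{l+1}$ is bilinear in $DX^l$ and $\bfm^{l+1}$. Since $X^l$ is tangent, the energy estimate has no boundary term, and
\begin{equation}\label{transport}
\frac d{dt}[\bfm^{l+1}]_k\lesssim\sum_{\substack{i,j\leq k\\i+j\leq k+1}}\big\||\p^i\bX^l|\,|\p^j\bfm^{l+1}|\big\|.
\end{equation}
In each product we put the factor with fewer derivatives in $L^\infty$. By \eqref{trace}, this costs $n$ derivatives.

For $k=2n+1$, only norms of order at most $k$ appear. If $\ell$ is large, the coefficients are bounded at this order in terms of $R$ alone. Hence $[\bfm^l]_{2n+1}$ is bounded uniformly in $l$ for $t\leq T_0(R)$.

For $k>2n+1$, the factor in $L^\infty$ involves only norms of order less than $k$. Assume that $[\bfm^l]_j\lesssim A_j$ for all $j<k$ and all $l$. Then \eqref{Xm}, \eqref{transport} and \eqref{product} give
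\[
[\bfm^{l+1}]_k(t)\lesssim A_k+\int_0^t\big([\bfm^{l+1}]_k+[\bfm^l]_k\big).
\]
So $[\bfm^l]_k+[\bX^l]_k\lesssim A_k$ on the same time interval.

We now admit time derivatives in $[\cdot]_k$, one at a time. The transport equation and \eqref{product} bound one more time derivative of $\bfm^{l+1}$. Corollary~\ref{cor:helm} then bounds one more of $\bX^{l+1}$. Thus the estimate holds for all derivatives in $(\lambda,t,x)$.

Finally, \eqref{helmest} with $k=0$ and the $L^2$ transport estimate give
\[
\|\bfm^{l+1}-\bfm^l\|(t)\lesssim\int_0^t\|\bfm^l-\bfm^{l-1}\|.
\]
The iterates therefore converge in $L^2$, and in $C^\infty$ by the uniform bounds. The same inequality proves uniqueness. Tameness follows from \eqref{trace} and, for $\phi$, the Poincar\'e inequality.
\end{proof}

\subsubsection{The equation for $w$}
Let $\Pi$ subtract from a function on $\Gamma$ its mean. The pressure may be changed by a function of $t$, so the remaining condition is
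\begin{equation}\label{F}
F(w,m_0):=\Pi\big[(p-\sigma H)\circ\Phi|_\Gamma\big]=0.
\end{equation}
By uniqueness in Proposition~\ref{prop:euler}, the values of $F$ on $[0,\tau]$ depend only on $m_0$ and the values of $w$ on $[0,\tau]$. The goal of this section is the following result.

\begin{thm}\label{thm:w}
Let $w_0,w_1\in C^\infty(\Gamma)$ satisfy $|w_0|_2<\epsilon_0$ and $\int_\Gamma w_1=0$, and let $m_0\in C^\infty(\mc B;\R^n)$. Then for some $\tau>0$ the equation \eqref{F} has a smooth solution on $[0,\tau]$ with
\[
w(0)=w_0,\qquad w_t(0)=w_1,\qquad\int_\Gamma(w(t)-w_0)=0.
\]
Any two such solutions agree near $t=0$. If a sequence of such data converges to $(w_0,w_1,m_0)$ in $C^\infty$, then all but finitely many of its terms have solutions on $[0,\tau]$, and these converge to $w$ in $C^\infty$.
\end{thm}

We shall use the Nash--Moser theorem in the form and terminology of Hamilton.

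\begin{thm}[{\cite[Theorems~II.3.1.1 and III.1.1.1]{Ham}}]\label{thm:NM}
Let $\mc G$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $D\mc G(u)$ is bijective for every $u$, and that $(u,f)\mapsto D\mc G(u)^{-1}f$ is continuous and tame. Then $\mc G$ is locally invertible, and its local inverses are smooth and tame.
\end{thm}

The spaces $C^\infty([0,T]\times\Gamma)$ and $C^\infty(\mc B)$ are tame. So is the space $\mc E$ of flat functions on $[0,T]\times\Gamma$ that have mean zero for each $t$. Indeed, by Seeley extension they are direct summands of the spaces in \cite[Section~II.1.3]{Ham}.

For $T\leq T_0(R)$, let $\mc U$ be the convex open set of pairs $(w,m_0)$ that satisfy \eqref{small} and $|w|_\ell+|m_0|_\ell<R$.

\begin{lem}\label{lem:smooth}
The map $F$ is smooth and tame on $\mc U$. The maps from $(w,m_0)$ to $v\circ\Phi$ and $p\circ\Phi$ are continuous into $C^\infty([0,T]\times\bO)$.
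\end{lem}
\begin{proof}
After rescaling its parameter, a short piece of any smooth curve in $\mc U$ satisfies the hypotheses of Proposition~\ref{prop:euler}. So the three maps take smooth curves to smooth curves. For maps between open subsets of Fr\'echet spaces, this implies that all iterated directional derivatives exist and are jointly continuous \cite[3.18 and 4.11]{KrM}.

Applying Proposition~\ref{prop:euler} to the line $u+\lambda h$ gives tame estimates for $D^jF(u)(h,\dots,h)$ when $h$ is small. Homogeneity and polarization give them in general.
\end{proof}

\subsection{The linearized equation}
Fix $(w,m_0)\in\mc U$. Consider a variation $\delta w$ with $\delta w(0)=0$, keeping $m_0$ fixed, and put $\dot w=\delta w+\delta c$. Let $\kappa(t)$ be the flow of $X$, so that $\eta=\Phi\circ\kappa$ is the particle map. Its Jacobian is $J_0=J(0)$, which depends neither on $t$ nor on the variation. Let $\mc J$ be the Jacobian of $\eta\colon\Gamma\to\Gamma_t$.

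\begin{lem}\label{lem:linearization}
Define
\begin{equation}\label{z}
\xi=J_0(D\eta)^{-1}\delta\eta,\qquad z=\mc J\cdot(\rho_{w+c}\,\dot w)\circ\kappa,
\end{equation}
and
\[
g=J_0^{-1}D\eta^TD\eta,\qquad\omega=J_0^{-1}\big(D\eta^TD\eta_t-D\eta_t^TD\eta\big).
\]
Then \eqref{lin1} holds for a smooth function $\theta$. Up to a function of $t$,
\begin{equation}\label{dF}
(\delta F)\circ\kappa=-\theta_t-Pz,
\end{equation}
where $P$ has the form \eqref{lin2}. The coefficients $g,\omega,\ba,\bc$ are tame in $(w,m_0)$.
\end{lem}
\begin{proof}
The Piola identity gives $\dv\xi=\delta\det D\eta=0$. Since $\eta(B)\subset\Sigma$, we have $\xi\cdot\nu=0$ on $B$. On $\Gamma$ we have $\delta\Phi=\dot w\,Z\circ\Phi$. So the normal displacement $\zeta$ of $\Gamma_t$ satisfies $\zeta\circ\Phi=\rho_{w+c}\dot w$, and $\xi\cdot\nu=\mc J\,\zeta\circ\eta=z$.

Pulling back \eqref{euler} and \eqref{p} by $\kappa$, and writing $\hat\phi=\phi\circ\kappa$, we get
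\[
D\eta^T\eta_t=m_0+\nabla\hat\phi,\qquad\hat\phi_t=\tfrac12|\eta_t|^2-(p+V)\circ\eta.
\]
The variation of $D\eta^T\eta_t$ is
\[
\nabla(\delta\eta\cdot\eta_t)-D\eta_t^T\delta\eta+D\eta^T\delta\eta_t=\nabla(\delta\eta\cdot\eta_t)+g\xi_t+\omega\xi.
\]
This proves \eqref{lin1} with $\theta=\delta\hat\phi-\delta\eta\cdot\eta_t$. Since $\eta_{tt}=-\nabla(p+V)\circ\eta$, we also find that $\theta_t=-(\delta p)\circ\eta$, where $\delta p$ is the Eulerian variation.

The variation of the mean curvature under the normal displacement $\zeta$ is $-\Delta_{\Gamma_t}\zeta-|\mathrm{II}|^2\zeta$, where $\mathrm{II}$ is the second fundamental form. Including the tangential part of $\delta\Phi$, we obtain
\[
\delta\big[(p-\sigma H)\circ\Phi\big]=\Big(\delta p+\sigma\Delta_{\Gamma_t}\zeta+\frac{b}{Z\cdot\nu}\,\zeta\Big)\circ\Phi,
\]
where
\[
b=(Z\cdot\nu)\big(\p_\nu p+\sigma|\mathrm{II}|^2\big)+Z\cdot\nabla_{\Gamma_t}(p-\sigma H).
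\]
This is \eqref{dF} with $Pz=-\big(\sigma\Delta_{\Gamma_t}\zeta+b\zeta/(Z\cdot\nu)\big)\circ\eta$.

The pullback of $\Delta_{\Gamma_t}$ by $\eta$ is $\mc J^{-1}\dv_\Gamma(\ba_0\nabla_\Gamma\,\cdot)$ with $\ba_0$ positive definite, and
\[
\mc J^{-1}\dv_\Gamma\big(\ba_0\nabla_\Gamma(\mc J^{-1}z)\big)=\dv_\Gamma(\mc J^{-2}\ba_0\nabla_\Gamma z)+\mc J^{-1}\dv_\Gamma(\ba_0\nabla_\Gamma\mc J^{-1})\,z.
\]
Also, $(Z\cdot\nu)\circ\eta$ is a smooth positive multiple of $\rho$. Hence $P$ has the required form. Tameness follows from Proposition~\ref{prop:euler} and Section~\ref{sect:tame}, since dividing a function that vanishes on $\gamma$ by $\rho$ costs one derivative.
\end{proof}

Note that $P$ has this form whether or not $F(w,m_0)=0$. This allows us to invert the linearization on all of $\mc U$.

\begin{prop}\label{prop:inverse}
For $(w,m_0)\in\mc U$, the map $D_wF(w,m_0)$ is a bijection of $\mc E$. The inverse, as a function of $(w,m_0,f)$, is continuous and tame. It vanishes on $[0,\tau]$ whenever $f$ does.
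\end{prop}
\begin{proof}
If $\delta w\in\mc E$, then $z$ is flat. By \eqref{interior} and $\xi(0)=0$, so are $\xi$ and $\nabla\theta$, and hence $\delta F\in\mc E$. If $\delta F=0$, we adjust $\theta$ by a function of $t$, and Proposition~\ref{prop:lin} gives $z=0$. Then $\delta w=\Pi\dot w=0$.

Given $f\in\mc E$, solve \eqref{lin1}--\eqref{lin2} with right side $-f\circ\kappa$. The resulting $z$ vanishes on $\gamma$, so \eqref{z} defines a smooth flat function $\dot w$. Put $\delta w=\Pi\dot w$. Since $\int_\Gamma z=0$, the variation $\dot w$ preserves the volume, and so $\delta w+\delta c=\dot w$.

Lemma~\ref{lem:linearization} now produces a second solution of \eqref{lin1} with the same $z$. By \eqref{interior} and Gronwall's inequality, it has the same $\xi$ and $\nabla\theta$. Thus $\delta F=f$.

The tame estimate and the last assertion follow from Proposition~\ref{prop:lin}. Along a convergent sequence $(w^j,m_0^j,f^j)$, the solutions $\delta w^j$ are bounded in $C^\infty$, hence precompact. Injectivity identifies every limit point, which proves continuity.
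\end{proof}

\subsection{The initial data}
The next lemma is the reason why no compatibility conditions appear.

\begin{lem}\label{lem:formal}
For $|w_0|_2<\epsilon_0$ there is a linear bijection $\mc K_{w_0}$ of $\Pi C^\infty(\Gamma)$ with the following property. Let $(w,m_0),(w',m_0)\in\mc U$, $w(0)=w_0$ and $k\geq0$. If
\[
w'-w=\frac{t^{k+2}}{(k+2)!}h+O(t^{k+3})
\]
with $h\in\Pi C^\infty(\Gamma)$, then
\[
F(w',m_0)-F(w,m_0)=\frac{t^k}{k!}\mc K_{w_0}h+O(t^{k+1}).
\]
The map $(w_0,f)\mapsto\mc K_{w_0}^{-1}f$ is continuous in $C^\infty$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:linearization} with $\delta w=w'-w$, at any point of the segment from $w$ to $w'$. Then $z=O(t^{k+2})$. By \eqref{interior}, $\xi=O(t^{k+2})$ and $\nabla\theta=O(t^{k+1})$. So $\Theta=\p_t^{k+1}\theta(0)$ is a smooth solution of
\begin{equation}\label{Theta}
\dv(g_0^{-1}\nabla\Theta)=0,\qquad
\nu\cdot g_0^{-1}\nabla\Theta=\begin{cases}0&\text{on }B,\\ \mc J(0)\rho_{w_0}(h+c_h)&\text{on }\Gamma.\end{cases}
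\end{equation}
Here $g_0=g(0)$ and $\mc J(0)$ depend only on $w_0$, and $c_h$ is the constant that makes the total flux zero. By \eqref{dF}, we have $\delta F=\frac{t^k}{k!}\mc K_{w_0}h+O(t^{k+1})$ with $\mc K_{w_0}h:=-\Pi(\Theta|_\Gamma)$. Integration along the segment gives the expansion.

If $\Theta$ is constant on $\Gamma$, integration by parts gives $\nabla\Theta=0$, and so $h=0$. Conversely, let $f\in\Pi C^\infty(\Gamma)$. Solve the first equation of \eqref{Theta} with $\Theta=-f$ on $\Gamma$ and zero flux on $B$. Lemma~\ref{lem:dir}, applied to $\Theta+Ef$, shows that $\Theta\in C^\infty(\bO)$. The flux of $\Theta$ on $\Gamma$ has integral zero, and it vanishes on $\gamma$ because $\Gamma$ and $B$ are tangent there. It is therefore of the form in \eqref{Theta} with $h$ smooth, and $\mc K_{w_0}h=f$.

Continuity follows from the uniform bounds in Lemma~\ref{lem:dir}, compactness and uniqueness.
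\end{proof}

\subsection{Proof of Theorem~\ref{thm:w}}
Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{enumerate}
\item\textbf{An approximate solution.} By Lemma~\ref{lem:formal}, the conditions $\p_t^kF|_{t=0}=0$ determine, successively and uniquely, the Taylor coefficients $w_{k+2}=\p_t^{k+2}w(0)\in\Pi C^\infty(\Gamma)$. Each step involves only a polynomial in $t$ on an arbitrarily short interval, and each $w_k$ depends continuously on the data. Borel's lemma gives a smooth $\bar w$ with these coefficients and with $\bar w-w_0$ of mean zero. We choose $R$, and then $T$, so that $(\bar w,m_0)\in\mc U$. Then $F(\bar w,m_0)\in\mc E$.

\item\textbf{Existence.} For $(\tilde w,\tilde m,u)$ near $(\bar w,m_0,0)$, with $u\in\mc E$, set
\[
\mc G(\tilde w,\tilde m,u)=\big(\tilde w,\ \tilde m,\ F(\tilde w+u,\tilde m)-F(\tilde w,\tilde m)\big).
\]
The last component lies in $\mc E$ by Lemma~\ref{lem:formal}. The map $\mc G$ is smooth and tame by Lemma~\ref{lem:smooth}. Its derivative is triangular, so Proposition~\ref{prop:inverse} verifies the hypotheses of Theorem~\ref{thm:NM}. We obtain a smooth local inverse $u=\mc S(\tilde w,\tilde m,f)$, defined for $(\tilde w,\tilde m)$ near $(\bar w,m_0)$ and $f$ in a convex open neighborhood $\mc N$ of $0$ in $\mc E$.

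Since $F(\bar w,m_0)$ is flat, $f=-\chi(t/\tau)F(\bar w,m_0)$ tends to $0$ in $\mc E$ as $\tau\to0$. Fix $\tau$ so that $f\in\mc N$. Then $w=\bar w+\mc S(\bar w,m_0,f)$ solves \eqref{F} on $[0,\tau]$.

\item\textbf{Uniqueness.} If $w^1,w^2$ are solutions, then $w^i-\bar w$ is flat by step (1). Put $u^i=\chi(t/\tau')(w^i-\bar w)$ and $f^i=F(\bar w+u^i,m_0)-F(\bar w,m_0)$. For small $\tau'$ we have $f^i\in\mc N$ and $u^i=\mc S(\bar w,m_0,f^i)$. Moreover, $f^1=f^2$ on $[0,\tau']$. Now
\[
u^1-u^2=\int_0^1D_f\mc S\big(\bar w,m_0,f^2+\lambda(f^1-f^2)\big)(f^1-f^2)\,d\lambda,
\]
and $D_f\mc S$ is an inverse of $D_wF$. Proposition~\ref{prop:inverse} gives $w^1=w^2$ on $[0,\tau']$.

\item\textbf{Continuous dependence.} For a convergent sequence of data we have $w_k^j\to w_k$ for each $k$. In particular, $w^j_k-w_k$ is bounded in $C^\infty$ uniformly in $j$. If $\tau_k\to0$ fast enough, the series
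\[
\bar w^j=\bar w+\sum_{k\geq0}\chi(t/\tau_k)\frac{t^k}{k!}(w_k^j-w_k)
\]
converges in $C^\infty$ uniformly in $j$. Hence $\bar w^j\to\bar w$. The functions $f^j=-\chi(t/\tau)F(\bar w^j,m_0^j)$ lie in $\mc E$ and tend to $f$. For large $j$, the functions $\bar w^j+\mc S(\bar w^j,m_0^j,f^j)$ are therefore solutions on $[0,\tau]$, and they tend to $w$.\qed
\end{enumerate}

\section{Well-posedness for \eqref{WW}}
We can now state and prove the full version of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:full}
Let $(\Om_0,v_0)$ be as in Theorem~\ref{thm:main}. There is $T>0$ such that the following statements hold.
\begin{enumerate}
\item There is a smooth perfectly wetting solution $(\Psi_t(\Om_0),v,p)$ on $[0,T]$ with these data.
\item Two smooth perfectly wetting solutions with these data agree as long as both exist.
\item Let $(\Psi^j(\Om_0),v_0^j)$ be data as in Theorem~\ref{thm:main}, with $\Psi^j$ admissible. Suppose that $\Psi^j\to\mathrm{id}$ in $C^\infty_{\mathrm{loc}}$ and $v_0^j\circ\Psi^j\to v_0$ in $C^\infty(\overline{\Om_0})$. Then for large $j$ the corresponding solutions exist on $[0,T]$. Their domains can be written as $\Psi_t^j(\Om_0)$ in such a way that
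\[
(\Psi_t^j,\ v^j\circ\Psi_t^j,\ p^j\circ\Psi_t^j)\to(\Psi_t,\ v\circ\Psi_t,\ p\circ\Psi_t)\quad\text{in }C^\infty([0,T]\times\overline{\Om_0}).
\]
\end{enumerate}
\end{thm}

\subsection{Existence}
Take $\Om=\Om_0$ and $w_0=0$, and let $m_0$ be a smooth extension of $v_0$. Since $v_0$ is tangent to $B$, the function $v_0\cdot\nu$ on $\Gamma$ vanishes on $\gamma$. So $w_1=\Pi(v_0\cdot\nu/\rho)$ is smooth. Let $w$ be given by Theorem~\ref{thm:w}. Set $\Psi_t=\Phi(t)$, and define $v$ and $p$ by \eqref{v} and \eqref{p}. After a function of $t$ is added to $p$, all the equations \eqref{WW} hold.

It remains to check the initial velocity. The functions $\p_t(w+c)(0)$ and $v_0\cdot\nu/\rho$ differ by a constant, and both have integral zero against $\rho$. So they are equal, and $v_0-\Phi_t(0)$ is tangent. Hence $X=v_0-\Phi_t(0)$ and $\phi=0$ solve the second line of \eqref{euler} at $t=0$. This gives $v(0)=v_0$.

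\subsection{Uniqueness}
Consider any smooth perfectly wetting solution with these data. By Lemma~\ref{lem:chart}, for small $t$ we have $\Om_t=\Om_{\hat w(t)}$, with $\hat w$ smooth and $\hat w(0)=0$. Put $w=\Pi\hat w$. The volume is conserved, so $w+c=\hat w$. The kinematic condition gives $w_t(0)=w_1$.

Define $X$ by \eqref{v} and $m$ by the first line of \eqref{euler}. The one-form $GX+\mu-m$ vanishes at $t=0$. Integrating \eqref{momentum} along the flow of $X$ shows that it is a gradient at all times. Thus $(m,X)$ is the solution of \eqref{euler}, and \eqref{p} holds up to a function of $t$. Consequently $F(w,m_0)=0$.

By Theorem~\ref{thm:w}, two solutions with the same data agree for a short time. The set of times up to which they agree is closed, and the argument can be restarted from any such time. This proves (2).

\subsection{Continuous dependence}
By Lemma~\ref{lem:chart}, $\Psi^j(\Om_0)=\Om_{w_0^j}$ with $w_0^j\to0$ in $C^\infty$. Set
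\[
m_0^j=D\Phi_{w_0^j}^T\,(v_0^j\circ\Phi_{w_0^j}),\qquad
w_1^j=\Pi\big[\rho_{w_0^j}^{-1}\,(v_0^j\cdot\nu)\circ\Phi_{w_0^j}\big].
\]
Then $w_1^j\to w_1$, and $m_0^j\to m_0$ on $\bO$. The restriction map $C^\infty(\mc B)\to C^\infty(\bO)$ is onto and hence open, so the $m_0^j$ have extensions that converge to $m_0$ on $\mc B$. As above, the solutions given by Theorem~\ref{thm:w} yield solutions of \eqref{WW} with the prescribed data. Their convergence follows from Lemma~\ref{lem:smooth}. This proves Theorem~\ref{thm:full}, and with it Theorem~\ref{thm:main}.\qed

\appendix
\section{Coordinates for nearby domains}

\begin{lem}\label{lem:chart}
Let $\Psi$ be admissible and sufficiently $C^4$-close to the identity on a neighborhood of $\bO$. Then $\Psi(\Om)=\Om_w$ for a function $w\in C^\infty(\Gamma)$ that is small in $C^2$. This function vanishes if $\Psi=\mathrm{id}$, depends continuously on $\Psi$ in $C^\infty$, and is smooth in any parameter on which $\Psi$ depends smoothly.
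\end{lem}
\begin{proof}
Away from $\gamma$, the field $Z$ is transversal to $\Gamma$. There the implicit function theorem defines $w(x)$ as the unique small time at which the trajectory of $Z$ through $x\in\Gamma$ meets $\Psi(\Gamma)$.

Near $\gamma$ we have $y\circ\Psi=uy$ with $u$ smooth and close to $1$, because $\Psi$ preserves $\Sigma$. Hence
\[
\Psi(s,r,r^2)=(s',r',\tilde r^2),\qquad\tilde r=r\sqrt{u(s,r,r^2)},
\]
where $s'$ and $r'$ are smooth functions of $(s,r)$. The map $(s,r)\mapsto(s',\tilde r)$ is close to the identity and preserves $\{r=0\}$. So we can use $(s',\tilde r)$ as coordinates on $\{r\geq0\}$, and define $w(s',\tilde r)=\tilde r-r'$. Since $Z=-\p_r$ here,
\[
\Phi_w(s',\tilde r,\tilde r^2)=(s',r',\tilde r^2).
\]
The two definitions agree on their overlap, and $w$ has the stated dependence on $\Psi$.

We have shown that $\Phi_w(\Gamma)=\Psi(\Gamma)$. The regions $\Phi_w(B)$ and $\Psi(B)$ of $\Sigma$ have the same boundary and are both small deformations of $B$, so they coincide. For the same reason, $\Phi_w(\Om)=\Psi(\Om)$.
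\end{proof}

\end{document}
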